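# The coarse Menger conjecture for planar graphs, and the minor-closed classes in which it holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the coarse Menger conjecture, with the exact number of balls, for planar graphs and for graphs on any fixed surface. More generally, we determine all minor-closed classes in which it holds. They are the classes that exclude some binary tree with one path added through its odd leaves and another through its even leaves. In particular, the conjecture holds for $K_t$-minor-free graphs exactly when $t\le 7$. In arbitrary graphs it holds with balls of logarithmic radius, which is best possible.

## 1. Introduction

All graphs are finite. A class of graphs has the *coarse Menger property* if for all $k,c$ there is $\ell$ such that the following holds for every $G$ in the class and all $S,T\subseteq V(G)$.

> **(M)** Either there are $k+1$ $S$–$T$ paths pairwise at distance more than $c$, or there are at most $k$ balls of radius $\ell$ whose union meets every $S$–$T$ path.

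Albrechtsen, Huynh, Jacobs, Knappe and Wollan [3] and Georgakopoulos and Papasoglu [9] conjectured that the class of all graphs has this property, and proved the case $k=1$. Nguyen, Scott and Seymour [12] disproved the case $k=c=2$, using graphs of tree-width at most six. The planar case is conjectured in [13], and the bounded-genus case is raised in [6]. The best previous results are these.

- Divoux, Nguyen, Scott and Seymour [6] proved the property for graphs excluding a near-outerplanar minor. This covers bounded path-width and series-parallel graphs.
- Nguyen, Scott and Seymour [13] proved (M) for planar graphs with $S\cup T$ on one face.
- Albrechtsen [1] proved the property for graphs whose cycle space is generated by cycles of bounded length. This covers planar graphs with bounded face size.
- The *weak* property allows any bounded number of balls in place of $k$. Blažej, Pilipczuk and Protopapas [4] proved it for bounded genus, and Liu [10] for every proper minor-closed class.

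Let $B_d$ be the complete binary tree of depth $d$, with leaves $v_1,\dots,v_{2^d}$ from left to right. Let $D_d$ be obtained from $B_d$ by adding all edges $v_iv_{i+2}$.

**Theorem 1.1.** *For every $k\ge0$ there is $C_k$ such that, for all integers $c,d\ge1$, statement (M) holds with $\ell=C_k\,d\,c$ in every graph with no $D_d$ minor.*

**Theorem 1.2.** *A minor-closed class has the coarse Menger property if and only if it excludes some $D_d$. If it contains every $D_d$, the property already fails for $k=c=2$.*

**Corollary 1.3.**

1. *Planar graphs have the coarse Menger property. In graphs of Euler genus $g$, (M) holds with $\ell=O_k(c\log(g+2))$.*
2. *For each $t$, the $K_{4,t}$-minor-free graphs have the property.*
3. *The $K_t$-minor-free graphs have the property if and only if $t\le7$. The graphs of tree-width at most $t$ have it if and only if $t\le5$.*
4. *In every graph with $N\ge2$ vertices, (M) holds with $\ell=O_k(c\log N)$.*

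*For $k=c=2$, the logarithms in parts 1 and 4 are best possible.*

We make no attempt to optimise $C_k$.

**Outline.** We use induction on the number of paths, and require the paths to stay near a prescribed subgraph. Counting the augmenting steps needed to reach a vertex gives a level function. The induction hypothesis shows that each level is connected through nearby levels, so the graph looks like a long tube. Section 3 shows that local solutions in a tube can be glued with bounded loss.

The local solutions may use shortcuts outside the tube, and these may come close to one another. We merge close shortcuts. If merging goes too far, it builds a large binary tree attached to the tube. Using the Two Paths Theorem, we show that two paths can swap places anywhere along the tube, so such a tree extends to $D_d$.

**Notation.** Distances are taken in $G$ unless stated otherwise. The set $N_r(X)$ consists of the vertices at distance at most $r$ from $X$, and $X+x$ means $X\cup\{x\}$. We identify vertex sets with the subgraphs they induce.

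For real $c\ge0$, an *$(n,c)$-linkage* is a family of $n$ walks pairwise at distance more than $c$. It is *from $X$ to $Y$* if every walk starts in $X$ and ends in $Y$. Sections 2 and 3 apply to every graph.

## 2. Switching between linkages

The first lemma is a coarse form of Pym's linkage theorem. Its proof adapts the stable-matching approach to that theorem; see [5, 7].

**Lemma 2.1.** *Let $\mathcal A$ be an $(a,3c)$-linkage and $\mathcal B$ a $(b,3c)$-linkage. We can match some members of $\mathcal A$ with members of $\mathcal B$, and replace each matched pair $(A,B)$ by a walk consisting of*

- *an initial segment of $A$,*
- *a path of length at most $c$, called a connector, and*
- *a final segment of $B$,*

*so that the new walks and the unmatched members of $\mathcal A$ and $\mathcal B$ are pairwise at distance more than $c$.*

*Proof.* A *contact* is a pair of positions, $x$ on some $A\in\mathcal A$ and $y$ on some $B\in\mathcal B$, at distance at most $c$. Regard contacts as the edges of a bipartite multigraph. Each $A$ prefers earlier contacts and each $B$ prefers later ones, with ties broken arbitrarily. Take a stable matching [8], and join each matched pair by a shortest path at its chosen contact.

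Suppose that retained positions $x$ on $A$ and $y$ on $B$ form a contact, where $A$ and $B$ are not matched to each other. By stability, one of them, say $A$, prefers its chosen contact. Since $x$ is retained, that contact is also at $x$. Then two members of $\mathcal B$ are within $c$ of $x$, a contradiction. The case of $B$ is symmetric.

Each vertex of the connector of $(A,B)$ is within $c$ of both $A$ and $B$. It is therefore at distance more than $2c$ from all other original walks, and more than $c$ from all other connectors. ∎

We call this *switching from $\mathcal A$ to $\mathcal B$ with radius $c$*. If $A\in\mathcal A$ meets $B\in\mathcal B$, they cannot both be unmatched.

Given $S$ and $T$, an *$(n,c)$-step from $x$ to $y$* is an $(n,c)$-linkage from $S+x$ to $T+y$.

**Lemma 2.2.**

(a) *Given $(n,3c)$-steps from $x$ to $y$ and from $y$ to $z$, at most one switching of radius $c$ yields an $(n,c)$-step from $x$ to $z$.*

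(b) *Let $\mathcal P$ be an $(n-1,9c)$-linkage from $S$ to $T$, and let $\mathcal M$ be any $(n,9c)$-linkage. Then there is an $(n,c)$-step from some start of $\mathcal M$ to some end of $\mathcal M$. It is obtained by two switchings, of radii $3c$ and $c$, in which every connector has an end on $\mathcal P$.*

*Proof.* (a) We may assume that a walk $A$ of the first step ends at $y$ and a walk $B$ of the second starts at $y$, since otherwise one of the given steps works. Switch from the first step to the second. At least one of $A,B$ is matched. If $A$ is matched, keep the $n$ walks that begin along the first step. Otherwise keep the $n$ walks that finish along the second.

(b) Switch from $\mathcal P$ to $\mathcal M$ with radius $3c$. Let $\mathcal Q$ consist of the $n-1$ walks that begin along $\mathcal P$ and one unmatched member of $\mathcal M$. Now switch from $\mathcal Q$ to $\mathcal P$ with radius $c$. Every member of $\mathcal P$ is matched, since otherwise it would share its first vertex with another output walk. We obtain $n$ walks with the same starts as $\mathcal Q$. Of these, $n-1$ end in $T$, and the other ends in $T$ or at an end of $\mathcal M$. ∎

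For a vertex set $Z$, form $[Z]_c$ as follows. For $i=1,2,\dots$ in turn, add all paths of length at most $c/3^i$ with both ends in the current set. Thus $[Z]_c\subseteq N_{c/2}(Z)$.

**Lemma 2.3.** *Let $\mathcal A,\mathcal B$ be $(n,c)$-linkages. Let $W_1,\dots,W_{2n}$ be connected sets, pairwise at distance more than $c$, each meeting every member of $\mathcal A\cup\mathcal B$. Let $Z$ be the union of all these walks and sets. Then $[Z]_c$ contains an $(n,c/81^n)$-linkage from the starts of $\mathcal A$ to the ends of $\mathcal B$.*

*Proof.* Let $S$ be the set of starts of $\mathcal A$ and $T$ the set of ends of $\mathcal B$. Fix $y_j\in W_j$, and put $c_m=c/81^m$. We construct an $(m,c_m)$-linkage $\mathcal P_m$ from $S$ to $T$ for $m=0,\dots,n$, starting with the empty linkage.

Let $m<n$. Choose any $m+1$ of the sets $W_j$. In each, take a walk that visits every vertex of $W_j$ and ends at $y_j$. Switch from $m+1$ members of $\mathcal A$ to these walks, with radius $c_m/3$. Every walk of the first family meets every walk of the second, so all are matched.

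Apply Lemma 2.2(b) to $\mathcal P_m$ and the result. For one of the chosen $j$, we get an $(m+1,c_m/27)$-linkage from $S$ to $T+y_j$. Hence such a linkage exists for all but at most $m$ indices $j$. Symmetrically, for all but at most $m$ indices there is one from $S+y_j$ to $T$.

Since $2n>2m$, some index has both, and Lemma 2.2(a) gives $\mathcal P_{m+1}$. The radii used were $c/3^{4m+1},\dots,c/3^{4m+4}$, in this order, which proves the containment. ∎

## 3. Gluing linkages along a tube

Let $s\ge0$. An *$s$-tube of length $L$* is a set $Y\subseteq V(G)$, with an assignment of *levels* in $\{0,\dots,L\}$ to the vertices of $N_s(Y)$, such that:

- **(U1)** Vertices of $N_s(Y)$ at distance at most $\max(s,1)$ have levels differing by at most 1.
- **(U2)** For $0\le r\le s$ and $4\le p\le L-4$, some connected subset of $N_r(Y)$ contains all level-$p$ vertices of $N_r(Y)$ and has all its levels in $[p-4,p+4]$.

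The set in (U2) is called the *rung of $N_r(Y)$ at $p$*. Rungs at levels differing by at least 10 are at distance more than $s$.

A walk *crosses* $[a,b]$ if it goes from level $a$ to level $b$ with all its levels in $[a,b]$. A linkage crosses $[a,b]$ if all its walks do. Every walk in $N_s(Y)$ from a level at most $a$ to a level at least $b$ has a subwalk crossing $[a,b]$.

Fix $n\ge2$, and put
$$\varepsilon=27^{-n^2-1},\qquad u_m=20n^2\,8^{\,n^2-m},\qquad w(n)=8u_n .$$

Walks may move back and forth through the levels. The following structure gives us places where this is controlled. An *$n$-gate* with *centre* $t$ and *unit* $u\ge20n^2$ consists of $n$ triples $(A_j,K_j,C_j)$ such that:

- The *core* $K_j$ is connected and has levels in $[t-2u-1,t+2u+1]$.
- The *left arm* $A_j$ is a walk from level $t-4u$ to $K_j$, with levels in $[t-4u,t-3]$.
- The *right arm* $C_j$ is a walk from $K_j$ to level $t+4u$, with levels in $[t+3,t+4u]$.
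- The sets $A_j\cup K_j\cup C_j$ lie in $N_{s/4}(Y)$ and are pairwise at distance more than $\varepsilon s$.

**Lemma 3.1.** *In an $s$-tube, suppose that an $(n,s)$-linkage in $Y$ crosses an interval $I$ of length at least $w(n)$. Then there is an $n$-gate with $[t-4u,t+4u]\subseteq I$.*

*Proof.* Put $s_m=s/27^m$. Choose the largest $m\in[n,n^2]$ such that some $(m,s_m)$-linkage $\mathcal F$ in $Y$ crosses a subinterval of $I$ of length $8u_m$. Write this subinterval as $[t-4u,t+4u]$, where $u=u_m$. In the $j$th walk of $\mathcal F$, choose subwalks $A_j,E_j,C_j$ crossing, respectively,
$$[t-4u,t-u],\qquad [t-2u,t+2u],\qquad [t+u,t+4u].$$

*Case $m<n^2$.* We have $\operatorname{dist}(A_j,E_j)\le s_{m+1}$. Otherwise $A_j$, $E_j$ and the other $m-1$ walks would contain an $(m+1,s_{m+1})$-linkage crossing $[t-2u,t-u]$, an interval of length $8u_{m+1}$. Likewise $\operatorname{dist}(E_j,C_j)\le s_{m+1}$.

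For $j\le n$, let $K_j$ be $E_j$ together with shortest paths to $A_j$ and to $C_j$, and truncate the arms at these paths. The resulting triples are pairwise at distance more than $s_m-2s_{m+1}\ge\varepsilon s$, so they form a gate.

*Case $m=n^2$.* Choose $n^2$ rungs of $Y$, at levels 10 apart, with all their vertices at levels in $[t-2u,t-u]$. In each, take a walk visiting all its vertices. Choose the ends so that $n$ of these walks end on each of $E_1,\dots,E_n$.

Switch from $A_1,\dots,A_m$ to these walks with radius $s_m/3$. All are matched. This gives an $(n^2,s_m/3)$-linkage $\mathcal A'$ that starts at level $t-4u$, has levels at most $t-u+1$, and has $n$ walks ending on each $E_j$, $j\le n$.

Symmetrically, we get an $(n^2,s_m/3)$-linkage $\mathcal C'$ that ends at level $t+4u$, has levels at least $t+u-1$, and has $n$ walks starting on each $E_j$. We choose these starts after the last visit of $E_j$ to level $t$.

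Switch from $\mathcal A'$ to $E_1,\dots,E_n$ with radius $s_m/9$. If $E_j$ were unmatched, at most $n-1$ members of $\mathcal A'$ would be matched, so an unmatched member would meet $E_j$. Thus every $E_j$ is matched. Its retained segment starts below level $t$, so it still contains its $n$ starts of $\mathcal C'$.

Switch from the $n$ new walks to $\mathcal C'$ with radius $s_m/27=\varepsilon s$. Again all $n$ are matched. By their levels, these contacts lie on the retained segments of the $E_j$.

Let $K_j$ be the remaining segment of $E_j$ together with its two connectors. The parts before and after it, truncated at levels $t\mp4u$, are the arms. The radii used sum to at most $s/4$, so this is a gate. ∎

**Lemma 3.2 (gluing).** *Let $Y$ be an $s$-tube of length $L$, and let $S,T\subseteq Y$ lie at levels $0$ and $L$ respectively. Suppose that whenever $0\le a\le b\le L$ and $b-a\le4w(n)$, the set $Y$ contains an $(n,s)$-linkage that*

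- *goes from levels at most $a$ to levels at least $b$, and*
- *starts in $S$ if $a=0$, and ends in $T$ if $b=L$.*

*Then $N_s(Y)$ contains an $(n,\eta s)$-linkage from $S$ to $T$, where $\eta=\varepsilon/81^{2n}$.*

*Proof.* We may assume $L>4w(n)$. Divide $[0,L]$ into consecutive intervals of lengths between $w(n)$ and $2w(n)$, and choose an $n$-gate in each.

Consider consecutive gates, with centres $t<t'$ and units $u,u'$. Let $\mathcal M$ be an $(n,s)$-linkage in $Y$ crossing $[t+3u,t'-3u']$. Form $G^*$ by contracting each of the $2n$ cores to a vertex, and call all other vertices *ordinary*.

In $G^*$, the right arms of the first gate form an $(n,\varepsilon s)$-linkage, as do the left arms of the second. The contracted vertices are pairwise at distance more than $\varepsilon s$. Vertices with levels in $[t+3u,t'-3u']$ are more than $s$ from the cores, so distances up to $s$ between them are unchanged.

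A path of length at most $\varepsilon s$ in $G^*$ contains at most one contracted vertex. Each ordinary vertex on it is therefore joined to one of its ends through ordinary vertices. Hence, for $c\le\varepsilon s$:

> $(*)$ Every ordinary vertex of $[Z]_c$, formed in $G^*$, is within distance $c/2$ in $G$ of an ordinary vertex of $Z$.

Apply Lemma 2.3 in $G^*$ to the right arms of the first gate, the linkage $\mathcal M$, and $2n$ rungs of $N_{s/4}(Y)$, spaced 10 apart and lying within levels $[t+3u,t+4u]$. We get an $(n,\varepsilon s/81^n)$-linkage from the first cores to level $t'-3u'$.

By $(*)$, its ordinary vertices lie in $N_{s/2}(Y)$. So each of its walks meets every rung of $N_{s/2}(Y)$ lying within levels $[t'-4u',t'-3u']$. Apply Lemma 2.3 again, to this linkage, the left arms of the second gate, and $2n$ such rungs.

The result is an $(n,\eta s)$-linkage in $G^*$ from the first cores to the second. Call it a *piece*. By $(*)$ and (U1), its ordinary vertices lie in $N_s(Y)$ and have levels in $[t+2,t'-2]$. In the same way, one application of Lemma 2.3 gives a piece from $S$ to the first gate, and one gives a piece from the last gate to $T$.

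Expand the cores and concatenate the pieces. We obtain $n$ connected sets, each meeting $S$ and $T$. Two of their vertices at distance at most $\eta s$ have levels differing by at most 1, so they lie in a common piece, counting its cores. They therefore belong to the same one of the $n$ sets. ∎

## 4. Proof of Theorem 1.1

Call $H\subseteq V(G)$ *$(n,r)$-robust from $S$ to $T$* if, for every set $Z$ of fewer than $n$ vertices of $G$, some $S$–$T$ path in $H$ avoids $N_r(Z)$. Theorem 1.1 is the case $H=V(G)$, $n=k+1$ of the following.

**Theorem 4.1.** *For every $n\ge1$ there is $C$ with the following property. Let $c,d\ge1$ be integers, and let $G$ have no $D_d$ minor. If $H$ is $(n,Cdc)$-robust from $S$ to $T$, then $N_{Cdc}(H)$ contains an $(n,c)$-linkage from $S$ to $T$.*

The case $n=1$ is trivial, so let $n\ge2$. By induction there is an integer $\lambda\ge d$, with $\lambda=O_n(d)$, such that:

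> **(IH)** For $1\le m<n$ and every integer $c'\ge1$, if $H'$ is $(m,\lambda c')$-robust from $S'$ to $T'$, then $N_{\lambda c'}(H')$ contains an $(m,c')$-linkage from $S'$ to $T'$.

Let $R$ be a multiple of $6c$. The ratio $R/c$ will be fixed at the end and depends only on $n$. Put $\rho=40\lambda R$. We assume that $H$ is $(n,2\rho)$-robust and find the linkage in $N_{2\rho}(H)$. Since $\rho=O_n(dc)$, this suffices.

We may assume that every vertex of $H$ lies on an $S$–$T$ path in $H$, and that $S,T\subseteq H$. Put $F=N_\rho(H)$. From now on, a *step* means an $(n,R)$-step.

By (IH), fix an $(n-1,9R)$-linkage $\mathcal P$ from $S$ to $T$ in $N_{9\lambda R}(H)$. We also have:

> **(1)** If $J$ is a path of length at most $\rho$ from $x$ to $y$, then $F\cup J$ contains a step from $x$ to $y$.

Indeed, $H\setminus N_{\rho+10\lambda R}(x)$ is $(n-1,9\lambda R)$-robust. So (IH) gives an $(n-1,9R)$-linkage from $S$ to $T$ in $F$, at distance more than $R$ from $J$. Add $J$ to it.

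If $S\cap T\ne\emptyset$, applying (1) to a one-vertex path finishes the proof. So assume $S\cap T=\emptyset$.

### 4.1 Levels

For $x,y\in F$, there is a *move* from $x$ to $y$ if $\operatorname{dist}(x,y)\le\rho$ or $F$ contains a step from $x$ to $y$. Let $L\ge1$ be the least number of moves from $S$ to $T$.

The *level* $\tau(v)$ of $v\in F$ is the smaller of $L$ and the least number of moves from $S$ to $v$. Thus $S$ has level $0$ and $T$ has level $L$. Write $F[a,b]=\tau^{-1}([a,b])$. Then:

> **(2)** Vertices of $F$ at distance at most $\rho$ have levels differing by at most 1.
>
> **(3)** There is no $(n,9R)$-linkage in $F$ from levels at most $p$ to levels at least $p+2$.

For (3), apply Lemma 2.2(b) to $\mathcal P$ and such a linkage. The connectors lie within $3R$ of $\mathcal P$, and hence in $F$. We would get a move that raises the level by at least 2, which is impossible.

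**Claim 1.** *For $0\le p\le L-4$, all paths of $F$ crossing $[p,p+4]$ lie in one component of $F[p,p+4]$.*

*Proof.* Let $U_1$ be a component containing a crossing path of $H$, and let $U_2$ be the union of the other components. Suppose that $U_2$ contains a crossing path.

Let $a_i$ be the least number of balls of radius $9\lambda R$ meeting all crossing paths in $H\cap U_i$. Then $a_1\ge1$, and $a_1+a_2\ge n$ by robustness. Put $n_1=\min(a_1,n-1)$ and $n_2=n-n_1$.

By (IH), $N_{9\lambda R}(H\cap U_1)$ contains an $(n_1,9R)$-linkage crossing $[p+1,p+3]$. Each of its vertices is joined to $H\cap U_1$ by a path of length at most $9\lambda R$. By (2), that path lies in $F[p,p+4]$. So the linkage lies in $U_1$. By the same argument, so does its $9R$-neighbourhood.

If $n_2\ge2$, then $n_2\le\min(a_2,n-1)$, and we similarly get an $(n_2,9R)$-linkage in $U_2$ crossing $[p+1,p+3]$. If $n_2=1$, the assumed crossing path provides one. The union of the two linkages contradicts (3). ∎

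Let $4\le p\le L-4$, and let $v$ have level $p$. Follow a path in $F$ from $v$ towards $S$ until it first reaches level $p-4$ or $p+4$. This part contains a path crossing $[p-4,p]$ or $[p,p+4]$. A fixed path crossing $[p-4,p+4]$ contains paths of both kinds.

By Claim 1, all of level $p$ therefore lies in one component $W_p$ of $F[p-4,p+4]$. Consecutive sets $W_p$ intersect. Thus $F$ is a $0$-tube with rungs $W_p$.

By robustness and Menger's theorem, $H$ contains two disjoint $S$–$T$ paths. So Lemma 3.1 gives a 2-gate in every subinterval of $[0,L]$ of length $w(2)$.

### 4.2 Two paths can swap places

We use the following consequence of the Two Paths Theorem of Seymour [14] and Thomassen [15].

> Suppose that $k_1,k_2,k_1',k_2'$ are distinct vertices of a graph $\Gamma$, and there are no two disjoint paths joining $k_1$ to $k_1'$ and $k_2$ to $k_2'$. Then there is a vertex set $V'$ containing these four vertices, with two properties. First, each component of $\Gamma-V'$ has at most three neighbours. Second, if $\Gamma'$ is obtained from $\Gamma[V']$ by making the neighbourhood of each such component a clique, then $\Gamma'$ together with a new edge $k_1k_1'$ is planar.

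**Claim 2.** *Consider two 2-gates of $F$, with centres $t<t'$ and units $u,u'$. Put $a=t+4u$ and $b=t'-4u'$, and suppose $b-a\ge300$. Form $\Gamma$ from the union of $F[t+1,t'-1]$ and the four cores by contracting the first two cores to $k_1,k_2$ and the other two to $k_1',k_2'$. Then $\Gamma$ has disjoint paths joining $k_1$ to $k_1'$ and $k_2$ to $k_2'$.*

The numbering of the cores is arbitrary, so both pairings are possible.

*Proof.* Suppose not, and take $V'$ and $\Gamma'$ as above. Draw $\Gamma'+e$ in the plane, where $e$ is the new edge $k_1k_1'$. Call the members of $V'$ *nodes* and the components of $\Gamma-V'$ *cells*. Give $k_1,k_2$ level $t$ and $k_1',k_2'$ level $t'$, and call the other vertices of $\Gamma$ *ordinary*. By (2):

> $(\dagger)$ If $v\in N_{9R}(H)$ has level in $[a,b]$, then $N_{27R}(v)$ consists of ordinary vertices of $\Gamma$, with levels within 1 of $\tau(v)$.

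We will use planarity to construct a linkage forbidden by (3).

**(i) No cell contains a path crossing an interval $[q,q+27]\subseteq[a,b]$.**

Such a cell would meet the disjoint rungs $W_q,W_{q+9},W_{q+18},W_{q+27}$. One of them, say $W_p$, avoids its neighbours and hence lies in the cell. So the cell contains all of level $p$.

No single vertex of $\Gamma$ separates $\{k_1,k_2\}$ from level $p$. Indeed, any vertex misses

- one of the two right arms of the first gate,
- one of two disjoint rungs within $F[t+3u,t+4u]$, and
- one of two disjoint paths crossing $[t+3u,p]$,

and the union of these three is connected.

Hence there are two disjoint paths from $\{k_1,k_2\}$ to level $p$, lying below level $p$ except at their ends. Similarly there are two from $\{k_1',k_2'\}$, lying above level $p$ except at their ends. These paths contain four distinct neighbours of the cell, a contradiction.

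It follows that every walk in $\Gamma$ from a level at most $q$ to a level at least $q+27$ has a node with level in $[q,q+27]$. The same holds for walks in $\Gamma'$, by replacing added edges with paths through cells.

**(ii) Usable edges.**

Call an edge $xy$ of $\Gamma'$ between ordinary nodes *usable* if there is an $x$–$y$ walk in $\Gamma\cap N_{9R}(H)$, with no internal node, each of whose vertices is

- within $9R$ of $\{x,y\}$, or
- at distance more than $9R$ from every ordinary node.

Fix one such walk as the *lift* of $xy$. Its interior is empty or lies in one cell.

Let $Q$ be a path in $H\cap F[a,b]$ whose ends are nodes. Then its ends are joined by a walk of usable edges, all of whose nodes are within $9R$ of $Q$.

To see this, mark each vertex of $Q$ that is within $9R$ of an ordinary node, and join it to a nearest such node by a shortest path. These paths lie in $\Gamma$ by $(\dagger)$. If consecutive marked vertices are joined to different nodes, their two paths and the segment of $Q$ between them show that these nodes are joined by a usable edge.

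**(iii) A potential on faces.**

This part follows a standard planar method; compare [11, 13]. Call an edge of $\Gamma'$ *outer* if both ends have level at most $a+50$, or both have level at least $b-50$. Let $H'$ be the spanning subgraph of $\Gamma'$ formed by the outer and usable edges. Put $I=[a+100,b-100]$.

A *jump* goes from a face of $H'+e$ incident with $x$ to a face incident with $y$, where $x,y$ are ordinary nodes satisfying
$$x\in N_{9R}(H),\qquad \tau(x)\in I,\qquad \operatorname{dist}(x,y)\le27R.$$
By $(\dagger)$, the nodes on a shortest $x$–$y$ path form a walk of $\Gamma'$, which we call the *track* of the jump. These nodes are within $27R$ of $x$ and have levels in $[a+99,b-99]$.

Let $\Phi_0,\Phi_1$ be the faces on the two sides of $e$. Let $\varphi(\Phi)$ be the least number of jumps from $\Phi_0$ to $\Phi$, possibly infinite. We show that $\varphi(\Phi_1)\ge n$.

Suppose that fewer than $n$ jumps lead from $\Phi_0$ to $\Phi_1$. By the Jordan curve theorem, every $k_1$–$k_1'$ path of $H'$ meets one of their tracks. By robustness, $H$ has a path crossing $[a,b]$ at distance more than $2\rho$ from the nodes $x$ of these jumps. By (i), it contains nodes $z,z'$ with $\tau(z)\le a+27$ and $\tau(z')\ge b-27$. By (ii), some $z$–$z'$ walk of $H'$ avoids the tracks.

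The right arm at $k_1$ and the rungs $W_a,\dots,W_{a+27}$ contain a $k_1$–$z$ path of $\Gamma$ with levels at most $a+31$. Its nodes form a walk of outer edges avoiding the tracks. Similarly, $z'$ is joined to $k_1'$ avoiding the tracks. This is a contradiction.

**(iv) The linkage.**

For $1\le i\le n$, the edges separating faces with $\varphi<i$ from faces with $\varphi\ge i$ form a subgraph in which every degree is even. It contains $e$, so it contains a $k_1$–$k_1'$ path of $H'$. By (i), this path has a subpath $P_i$ with all levels in $I$, joining a level at most $a+127$ to a level at least $b-127$. All edges of $P_i$ are usable.

Let $i<j$, $x\in P_i$ and $y\in P_j$. Then $x$ is incident with a face having $\varphi\le i-1$, and $y$ with one having $\varphi\ge i+1$. No jump leads from the first to the second, so $\operatorname{dist}(x,y)>27R$.

Replace the edges of each $P_i$ by their lifts. Suppose that vertices $x,y$ on two different resulting walks are within $9R$. They cannot both be within $9R$ of nodes of their own paths. So we may assume that $x$ is more than $9R$ from every ordinary node.

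Then $x$ lies in a cell, and its level is in $[a,b]$ by (i). By $(\dagger)$, $y$ lies in the same cell. Lifts of two disjoint edges thus use this cell, giving it four neighbours, which is impossible.

The lifted walks therefore form an $(n,9R)$-linkage in $F$, contrary to (3). ∎

Put $w_0=2w(2)+600$, an absolute constant.

**Claim 3.** *There is no subdivision of $B_d$ in $G$ that meets $F$ exactly in its leaves $f_1,\dots,f_{2^d}$, listed from left to right, such that each term of*
$$0,\ \tau(f_1),\ \dots,\ \tau(f_{2^d}),\ L$$
*exceeds the previous term by at least $w_0$.*

*Proof.* Suppose there is one. For each $i$, put $p=\tau(f_i)$ and choose a 2-gate in each of
$$[p-150-w(2),\ p-150]\quad\text{and}\quad[p+150,\ p+150+w(2)].$$
Join their cores by two disjoint paths, using Claim 2. Join $f_i$ to the union of these paths by a minimal path in $W_p$.

Now use Claim 2 to join the right gate of $f_i$ to the left gate of $f_{i+1}$, for each $i$. Choose the pairing that puts $f_i$ and $f_{i+1}$ on different paths. The interiors of paths chosen between different pairs of consecutive gates use disjoint ranges of levels.

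After routing through the cores, we have two disjoint paths in $F$. The odd leaves attach in order to one, and the even leaves attach in order to the other. This gives a $D_d$ minor. ∎

### 4.3 Merging shortcuts

Take a shortest sequence of moves $x_0,\dots,x_L$ from $S$ to $T$, so that $\tau(x_t)=t$. If $F$ contains a step from $x_t$ to $x_{t+1}$, choose one. Otherwise choose an $x_t$–$x_{t+1}$ path $Q_t$ of length at most $\rho$.

Every vertex of $Q_t$ is within $\rho/2$ of one of its ends. So (2) gives:

> **(4)** If $v$ is within $\rho/8$ of $Q_t$, and $z\in F$ is within $3\rho/8$ of $v$, then $|\tau(z)-t|\le2$.

The *height* of a vertex is its distance from $F$. An *arch* of $Q_t$ is a maximal subpath with all heights greater than $\rho/8$ that contains a vertex of height greater than $\rho/4$. Its ends have height $\rho/8+1$, so its length is at least $\rho/4$.

Thus the ends of arches divide $Q_t$ into at most nine subpaths. Each is an arch or has all heights at most $\rho/4$. By (1), each gives a step.

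We now have a sequence of steps leading from $x_0$ to $x_L$. Those arising from the move from $x_t$ to $x_{t+1}$ have *time* $t$. There are at most nine of each time.

We shall shorten this sequence. Each step will have a time interval $[\alpha,\beta]$, initially a single time. Some steps will be represented by *leaps*. A leap is a connected set of vertices of height greater than $\rho/8$, containing the two vertices that its step joins. A path between these vertices in the leap, together with $\mathcal P$, is such a step. Initially the leaps are the arches.

Put $w_1=w_0+4$. Adapting the height argument of [6, 4.2], we maintain a *rank* $h\le d+1$ for each vertex $v$ of each leap $J$. If $J$ has interval $[\alpha,\beta]$, we require:

- **(a)** The vertex $v$ is within $hR$ of some $Q_t$ with $t\in[\alpha,\beta]$.
- **(b)** The set $J$ contains a tree consisting of a subdivision of $B_h$ and a possibly trivial path from $v$ to its root. The leaves of the subdivision are ends of arches. Their times lie in $[\alpha,\beta]$ and increase from left to right with gaps of at least $w_1$.

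Initially all ranks are 0, where $B_0$ is a single leaf. Note that (b) for $h$ implies (b) for every smaller value.

Suppose that two leaps $J,J'$, with intervals $[\alpha,\beta]$ and $[\alpha',\beta']$, satisfy
$$\alpha'-\beta\ge w_1\quad\text{and}\quad\operatorname{dist}(J,J')\le R.$$
Let $M$ be a shortest path between them. By (a), each vertex of $M$ is within $(d+2)R\le\rho/8$ of two paths $Q_t,Q_{t'}$ with $t'-t>4$. By (4), it has height greater than $3\rho/8$.

Replace $J$, $J'$ and all steps between them by the single leap $J\cup M\cup J'$, with interval $[\alpha,\beta']$. Old vertices keep a rank from $J$ or $J'$. If $h$ is the smaller rank of the ends of $M$, give the internal vertices of $M$ rank $h+1$.

Property (a) is preserved. If $M$ has internal vertices, then $J$ and $J'$ are disjoint. The two trees of depth $h$ at the ends of $M$, together with $M$, then give (b).

It remains to show that the new rank is not $d+2$. If it were, take the subdivision of $B_{d+2}$ from (b), and extend each leaf by a shortest path to $F$. The added vertices have height at most $\rho/8$, so they avoid the tree. By (4), the levels of the new leaves increase with gaps of at least $w_0$. By (2), the added paths are pairwise disjoint. The second of the four subtrees of depth $d$ now contradicts Claim 3.

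Each merge shortens the sequence, so the process stops. Number the final steps $0,\dots,q-1$. Let step $i$ go from $y_i$ to $y_{i+1}$ and have interval $[\alpha_i,\beta_i]$. Then $y_0=x_0$, $y_q=x_L$, and:

> **(5)** If leaps $i<j$ are within distance $R$, then $\alpha_j-\beta_i<w_1$.

### 4.4 The final tube

Let $Y_0$ be the union of $N_{\rho/4}(F)$ and the final leaps. It contains all the final steps. For $0\le t\le L$, put $g(t)=|\{i:\beta_i<t\}|$. Each time belongs to at most nine intervals. Hence $g(0)=0$, $g(L)=q$, and
$$0\le g(t+1)-g(t)\le9,\qquad i-8\le g(t)\le i\ \text{ for }t\in[\alpha_i,\beta_i]. \tag{6}$$

Call $v\in Y_0$ *low* if its height is at most $\rho/4$. For low $v$, put $\pi(v)=g(\tau(z))$, where $z$ is a nearest vertex of $F$. For other $v\in Y_0$, let $\pi(v)$ be the index of a leap containing $v$. Put $\kappa=9w_1+8$, an absolute constant. We have the following estimates.

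- For low $v,v'$ within distance $\rho/4$, (2) and (6) give $|\pi(v)-\pi(v')|\le9$.
- For low $v$ within distance $R$ of leap $i$, (a), (4) and (6) give $|\pi(v)-i|\le26$.
- For leaps $i,j$ within distance $R$, (5) and (6) give $|i-j|\le\kappa$.
- For $i<q$, the vertex $y_i$ is low and either equals $x_{\alpha_i}$ or lies on $Q_{\alpha_i}$. So $|\pi(y_i)-i|\le26$. Also $\pi(y_q)=q$.

In particular, $\pi$ differs by at most $\kappa$ on vertices of $Y_0$ within distance $R$.

Extend $\pi$ to $N_{R/3}(Y_0)$ by using a nearest vertex of $Y_0$. It then differs by at most $\kappa$ on vertices within distance $R/3$. Define
$$Y=N_{R/6}(Y_0),\qquad s=\frac{R}{3^{(4w(n)+2)\kappa}},\qquad \sigma=\lfloor\pi/\kappa\rfloor,\qquad L'=\lfloor q/\kappa\rfloor .$$

**Claim 4.** *With levels $\sigma$, the set $Y$ is an $s$-tube of length $L'$.*

*Proof.* Since $s\le R/6$ and $R\ge6$, levels are defined on $N_s(Y)$ and (U1) holds.

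For (U2), let $0\le r\le s$ and $4\le p\le L'-4$, and let $v\in N_r(Y)$ have $\sigma(v)=p$. Follow a shortest path from $v$ to the vertex of $Y_0$ used to define $\pi(v)$. If that vertex is not low, continue within leap $\pi(v)$ to a low vertex. Then follow a shortest path to $F$.

This walk lies in $N_r(Y)$. By the estimates above, $\pi$ stays within $\kappa$ of $\pi(v)$ along it. So it ends at a vertex whose $\tau$-level belongs to
$$\Theta=\{t:(p-1)\kappa\le g(t)\le(p+2)\kappa\}.$$

By (6) and $\kappa\ge36$, the set $\Theta$ is an interval contained in $[4,L-4]$. The union of the rungs $W_t$ for $t\in\Theta$ is connected, and its $\pi$-values lie in $[(p-2)\kappa,(p+3)\kappa]$. Adding the walks just constructed, for all $v$, gives the required rung. ∎

We check the remaining hypotheses of Lemma 3.2. The sets $S$ and $T$ have $\sigma$-levels $0$ and $L'$. Given $0\le a\le b\le L'$ with $b-a\le4w(n)$, put
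$$i=\max(0,(a-1)\kappa),\qquad j=\min(q,(b+1)\kappa).$$
Then $\sigma(y_i)\le a$ and $\sigma(y_j)\ge b$. Moreover, $y_i\in S$ if $a=0$, and $y_j\in T$ if $b=L'$.

Compose steps $i,\dots,j-1$ by Lemma 2.2(a), with successive radii $R/9,R/27,\dots$. There are at most $(4w(n)+2)\kappa$ steps, and the radii sum to at most $R/6$. We obtain an $(n,s)$-linkage in $Y$ from $S+y_i$ to $T+y_j$, as required.

Lemma 3.2 now gives an $(n,\eta s)$-linkage from $S$ to $T$ in $N_{R/3}(Y_0)$. The ratio $\eta s/R$ depends only on $n$. We may therefore fix $R/c$, depending only on $n$, so that $\eta s\ge c$.

Finally, by (a), every vertex of this linkage has height at most $\rho/2+(d+2)R\le\rho$. So the linkage lies in $N_{2\rho}(H)$. This proves Theorems 4.1 and 1.1. ∎

## 5. The characterisation and its consequences

We recall the counterexamples of [12]. Take $B_h$, with leaves $l_1,\dots,l_m$, and a disjoint path $z_1\cdots z_{2m+2}$. Join each $l_i$ to $z_{2i-1}$ and $z_{2i+2}$, and subdivide the edges outside $B_h$. We call the results *NSS graphs*.

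For every $\ell$, there is an NSS graph, with $h$ and the subdivision lengths both $O(\ell)$, in which (M) fails for $k=c=2$ [12]. These graphs have tree-width at most six; see [6].

**Proof of Theorem 1.2.** One direction is Theorem 1.1. For the other, it suffices to show that every NSS graph is a minor of some $D_d$.

Before subdivision, the edges outside $B_h$ form a ladder. Its rails are
$$z_1\,l_1\,z_4\,z_5\,l_3\,z_8\cdots\quad\text{and}\quad z_2\,z_3\,l_2\,z_6\,z_7\,l_4\cdots,$$
and its crossbars are the edges $z_{2i-1}z_{2i}$. The leaves $l_i$ lie alternately on the two rails, one between each two consecutive crossbars.

In $D_d$, use the paths through the odd and even leaves as rails. Each vertex at depth $d-1$ has a neighbour on each rail. For large $d$, choose a subdivision of $B_h$ in the tree whose leaves are at depth $d-1$. Space these leaves so that arbitrarily deep subtrees, disjoint from the subdivision, lie before, between and after them.

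Contract each chosen leaf into its neighbour on the appropriate rail. For each crossbar, use a long path between an odd and an even leaf in the corresponding unused subtree. With enough spacing, all paths are at least as long as required. Deleting and contracting edges then gives the NSS graph. ∎

**Proof of Corollary 1.3.**

*Part 1.* For $d\ge2$, contract each rail of $D_d$, and contract the vertices of depth at most $d-2$ to one vertex. This gives a $K_{3,2^{d-1}}$ minor. By Euler's formula, $K_{3,t}$ has Euler genus at least $(t-2)/2$. So graphs of Euler genus $g$ exclude $D_d$ for some $d=O(\log(g+2))$, and Theorem 1.1 applies.

*Parts 2 and 3.* Albrechtsen, Distel and Georgakopoulos [2] showed that $K_7$ and each $K_{4,t}$ are minors of NSS graphs. Each is therefore a minor of some $D_d$. Theorem 1.1 gives the positive statements, since graphs of tree-width at most five have no $K_7$ minor. The NSS graphs give the negative statements, since they have tree-width at most six and hence no $K_8$ minor.

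*Part 4.* A graph with $N$ vertices has no $D_d$ minor for $d=\lceil\log_2N\rceil$.

Finally, the NSS graph for radius $\ell$ has $2^{O(\ell)}$ vertices and edges, and hence Euler genus $2^{O(\ell)}$. So both logarithms are necessary. ∎

## References

1. S. Albrechtsen, *A coarse Menger theorem for hyperbolic graphs, finitely presented groups, and more*, arXiv:2606.17605.
2. S. Albrechtsen, M. Distel and A. Georgakopoulos, *Small counterexamples to the fat minor conjecture*, arXiv:2601.05761.
3. S. Albrechtsen, T. Huynh, R. W. Jacobs, P. Knappe and P. Wollan, *A Menger-type theorem for two induced paths*, SIAM J. Discrete Math. 38 (2024), 1438–1450.
4. V. Blažej, M. Pilipczuk and E. Protopapas, *A coarse Menger's Theorem for planar and bounded genus graphs*, arXiv:2605.11112.
5. R. Diestel and C. Thomassen, *A Cantor–Bernstein theorem for paths in graphs*, Amer. Math. Monthly 113 (2006).
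6. A. Divoux, T. Nguyen, A. Scott and P. Seymour, *Asymptotic structure. V. The coarse Menger conjecture in bounded path-width*, arXiv preprint, 2025.
7. T. Fleiner, *A fixed-point approach to stable matchings and some applications*, Math. Oper. Res. 28 (2003), 103–126.
8. D. Gale and L. S. Shapley, *College admissions and the stability of marriage*, Amer. Math. Monthly 69 (1962), 9–15.
9. A. Georgakopoulos and P. Papasoglu, *Graph minors and metric spaces*, Combinatorica 45 (2025).
10. C.-H. Liu, *Coarse Menger property of quasi-minor excluded graphs and length spaces*, arXiv:2605.10068.
11. C. McDiarmid, B. Reed, A. Schrijver and B. Shepherd, *Non-interfering network flows*, Proc. SWAT 1992.
12. T. Nguyen, A. Scott and P. Seymour, *A counterexample to the coarse Menger conjecture*, arXiv:2401.06685.
13. T. Nguyen, A. Scott and P. Seymour, *Asymptotic structure. VI. Distant paths across a disc*, arXiv:2509.07174.
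14. P. D. Seymour, *Disjoint paths in graphs*, Discrete Math. 29 (1980), 293–309.
15. C. Thomassen, *2-linked graphs*, European J. Combin. 1 (1980), 371–378.
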